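# Ground states lose order before the Nishimori point: the ±J model on ℤ^d and the toric code

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nishimori and Kitatani conjectured that the ferromagnetic phase boundary of the ±J Ising model is vertical from the Nishimori point down to zero temperature. We disprove this on ℤ^d for every d ≥ 2: the critical disorder at zero temperature is strictly smaller than on the Nishimori line. We also prove that minimum-weight matching, with natural tie-breaking rules, has a strictly suboptimal threshold on the toric code. Following an idea of Moitra, Perry and Wein, we construct a local adversary that is harmless to the optimizer but strictly shifts the information-theoretic threshold.

## 1. Introduction

### The problem

Let $B_k=\{-k,\dots,k\}^d$. For a vertex set $\Lambda$, let $E(\Lambda)$ be the set of edges with both ends in $\Lambda$. Let $\partial\Lambda$ be the set of vertices of $\Lambda$ with a neighbour outside, and $\Lambda^\circ=\Lambda\setminus\partial\Lambda$. The *gradient* of a spin configuration $\sigma$ is $\sigma_e=\sigma_u\sigma_v$, for $e=uv$.

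In the ±J model the couplings $J_e\in\{\pm1\}$ are independent and equal $-1$ with probability $p\le1/2$. The Gibbs measure $\langle\cdot\rangle_\beta$ has weights $e^{-2\beta H_J}$, where
$$H_J(\sigma)=\#\{e:J_e\sigma_e=-1\}$$
counts unsatisfied edges. At $\beta=\infty$ it is uniform on the ground states. Write $\langle\cdot\rangle^+_{K,\beta}$ for the measure on $B_K$ with $\sigma=+1$ on $\partial B_K$. With $\beta_p=\frac12\log\frac{1-p}p$, put
$$m(p,\beta)=\limsup_{K\to\infty}\big|\mathbb E_p\langle\sigma_0\rangle^+_{K,\beta}\big|,\qquad q_K(p)=\mathbb E_p\langle\sigma_0\rangle^+_{K,\beta_p},$$
$$p_N=\sup\{p:m(p,\beta_p)>0\},\qquad p_0=\sup\{p:m(p,\infty)>0\}.$$
It is known that $0<p_N<1/2$ for $d\ge2$. The lower bound follows from [1] (see also [8]), and the upper bound from high-temperature uniqueness.

We use the standard Bayesian form of the model [9, 12]. Let $\xi$ be uniformly random on $B_{K-1}$ and $+1$ elsewhere. Observe $J_e=\xi_e\eta_e$, where the $\eta_e$ are independent signs equal to $-1$ with probability $p$. The posterior of $\xi$ is $\langle\cdot\rangle^+_{K,\beta_p}$. If $g$ is a function of the spins outside $B_{K-1}$, the substitution $\sigma\to\xi\sigma$ gives
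$$\mathbb E_p\langle\sigma_0g\rangle_\beta=\mathbb E\big[\xi_0\langle\sigma_0g\rangle_{\beta,J}\big],\qquad q_K(p)=\mathbb E\big[\mathbb E[\xi_0\mid J]^2\big].\tag{1}$$
So $q_K(p)$ is nonincreasing in $K$ and $p$. For $|g|\le1$ we get Nishimori's inequality
$$|\mathbb E_p\langle\sigma_0g\rangle_\beta|\le q_K(p)^{1/2},\tag{2}$$
and hence $p_0\le p_N$. Nishimori [13] and Kitatani [10] argued that the phase boundary is vertical below the Nishimori point, so that $p_0=p_N$.

### Previous results

Simulations contradict the conjecture. In $d=2$ they give $p_0\approx0.1031$ and $p_N\approx0.1093$; see Wang, Harrington and Preskill [15].

Rigorous results concern other models. Carlson et al. [5] found a reentrant local bifurcation on the Bethe lattice. The strongest results are due to Pei [14]. He proves that the boundary is vertical in the Sherrington–Kirkpatrick model. With computer assistance, he proves reentrance (loss of order on cooling) in mean-field multi-spin models, and at one disorder strength on a lattice in which each bond of $\mathbb Z^2$ is replaced by a gadget of 20,032 edges. As he notes, these results say nothing about $\mathbb Z^d$.

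To my knowledge, the best comparison on $\mathbb Z^d$ has remained $p_0\le p_N$. For the toric code [6], the gap between the matching threshold and the optimal threshold was likewise known only numerically.

### New results

The first theorem is Nishimori's inequality with a strict gain in $p$.

**Theorem 1.** Let $d\ge2$ and let $I\subset(0,1/2)$ be compact. There are $\delta,C,R>0$ such that the following holds for $p\in I$, $\beta\in(0,\infty]$ and $K>2R$. Take any box or torus containing $B_K$, with free, periodic or nonrandom fixed boundary conditions. For every function $g$ of the spins outside $B_{K-1}$ with $|g|\le1$,
$$|\mathbb E_p\langle\sigma_0g\rangle_\beta|\le C\,q_{K-R}(p+\delta)^{1/2}+CK^de^{-2\beta}.$$

**Corollary 2.** For every $d\ge2$ we have $p_0<p_N$. More precisely, there is $\delta>0$ such that for all $p>p_N-\delta$,
$$m(p,\infty)=0\qquad\text{and}\qquad\lim_{\beta\to\infty}m(p,\beta)=0.$$

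*Proof.* For $p>p_N$ use (2). Otherwise apply Theorem 1 with $I=[p_N/2,p_N]$ and $g=1$, decreasing $\delta$ so that $\delta<p_N/2$. Since $p+\delta>p_N$, we have $q_K(p+\delta)\to0$. Let the volume, then $\beta$, then $K$ tend to infinity. ∎

Taking $g=\sigma_y$ shows that the averaged ground-state two-point function also decays for these $p$.

Next consider the $L\times L$ toric code with independent bit flips of probability $p$ and perfect syndrome measurements. Let $P_L^{\rm ML}(p)$ be the failure probability of the optimal decoder. Let $P_L^{\rm MW}(p)$ be that of minimum-weight matching, with any one of these tie-breaking rules:

- choose a uniformly random minimum-weight correction;
- choose the lexicographically first one, for a fixed order of the edges;
- choose at random among the logical classes containing the most minimum-weight corrections.

The thresholds $p_{\rm ML}$ and $p_{\rm MW}$ are the suprema of the $p\le1/2$ for which these probabilities tend to $0$.

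**Theorem 3.** For compact $I\subset(0,1/2)$ there is $\delta>0$ such that, for all large $L$ and all $p\in I$,
$$P_L^{\rm ML}(p+\delta)\le2P_L^{\rm MW}(p).$$
Consequently $p_{\rm MW}<p_{\rm ML}$.

**What is not proved.** The constant $\delta$ is far smaller than the numerical gap. For $p$ just below $p_N$, the magnetization vanishes at temperature zero and tends to zero with the temperature. I do not prove that it vanishes at a fixed small positive temperature, as [14] does for its models.

### The idea

Moitra, Perry and Wein [11] showed that seemingly helpful local changes to a stochastic block model strictly shift its reconstruction threshold. Hence an algorithm that is robust to such changes cannot reach the threshold.

We apply this principle to energy minimization. A shell of frustrated plaquettes can keep all ground-state domain walls away from a small core. Our adversary removes the frustration in such cores, which leaves the ground states elsewhere unchanged (§2).

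The main task is to show that this costs a Bayesian observer as much as raising the noise on every edge. There is no formula for the threshold, so we use a differential inequality (§5), in the manner of Aizenman and Grimmett's essential enhancements [2]. Their surgery on pivotal paths is replaced by a calculus for moving correlations (§§3–4).

Throughout, $c,C>0$ denote constants that depend only on $d$ and on a compact range of noise levels.

## 2. The adversary

In §4 we fix an integer $n$ and boxes $Q\subset D^\circ$ and $D\subset B_{n-1}$, depending only on $d$. We call $B_n$ the *cell* and $Q$ its *core*, and use the same words for translates. A configuration on $B_n$ is *minimal* if it minimizes $H_J$ given its values on $\partial B_n$.

**Definition.** Couplings on $E(B_n)$ are *sealed* if, however the couplings on $E(Q)$ are changed, every minimal configuration is constant on $\partial D$.

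Being sealed does not depend on the couplings of the core. The adversary acts on a cell as follows: **if the cell is sealed, it sets all couplings of the core to $+1$.**

**Lemma 4.** Let $\bar J$ be obtained from $J$ by the adversary acting on $k$ disjoint cells. Consider the Gibbs laws, under $J$ and $\bar J$, of the spins outside the interiors of these cells. Their total variation distance is at most $Cke^{-2\beta}$.

*Proof.* It suffices to treat one sealed cell and finite $\beta$. Let $Z_J(\zeta)$ be the partition function of the cell with boundary values $\zeta$. Restrict the sum to configurations that are constant on $\partial D$. This keeps all minimizers, so it changes the sum by a factor $1+O(e^{-2\beta})$.

By spin-flip symmetry, the restricted sum equals $Z^{\rm out}(\zeta)Z^{\rm in}_J$, where $Z^{\rm in}_J$ is the partition function of $D$ with plus boundary values. The first factor does not depend on the core couplings. The second does not depend on $\zeta$, so it cancels on normalization. ∎

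## 3. Moving a correlation

Let $\Omega\supset B_{5n+2}$ be a box. Let $W>0$ and $\phi$ be functions of the spins on $\partial\Omega$, both invariant under the global flip. Let the numbers $b_e$ lie in a fixed compact subset of $(0,\infty)$. Define
$$\mu_J(\sigma)\propto W(\sigma_{\partial\Omega})\exp\Big(\sum_{e\in E(\Omega)}b_eJ_e\sigma_e\Big),\qquad F(J)=\mu_J(\phi).\tag{3}$$
No constant below depends on $W$ or $\phi$. Write $J^e$ for $J$ with the sign at $e$ reversed.

**Proposition 5.** One can choose $n,Q,D$ so that, for all $J$ and all $e\in E(B_{n+2})$,
$$|F(J)-F(J^e)|\le C\max|F(J')-F(J'')|.$$
The maximum is over pairs $J',J''$ that are sealed in $B_n$ and differ only on $E(Q)$.

This section develops the tools, and §4 gives the proof. For $\Lambda\subset\Omega^\circ$, let $\omega(\Lambda,J)$ be the oscillation (maximum minus minimum) of the conditional expectation $\mu_J(\phi\mid\sigma_\Lambda)$. Two facts are immediate:

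- $\omega(\Lambda,J)$ is nondecreasing in $\Lambda$.
- $\mu_J(\phi\mid\sigma_\Lambda)$ does not depend on the couplings in $E(\Lambda)$. In particular, $|F(J)-F(J^e)|\le\omega(\Lambda,J)$ for $e\in E(\Lambda)$.

The next lemma gives two ways to remove a vertex. The first is an analogue of the zero-forcing rule [4].

**Lemma 6.** Let $v\in\Lambda\subset\Omega^\circ$ and $\Lambda'=\Lambda\setminus\{v\}$.

(a) If $v$ has a neighbour $u\in\Lambda$ all of whose neighbours lie in $\Lambda$, then $\omega(\Lambda,J)\le C\omega(\Lambda',J)$.

(b) If $v$ has distinct neighbours $u_1,u_2\in\Lambda$, then $\omega(\Lambda,J)\le C\omega(\Lambda',J')$ for some $J'\in\{J,J^{vu_1},J^{vu_2}\}$.

*Proof.* With $\zeta=\sigma_{\Lambda'}$, write
$$\mu_J(\phi\mid\sigma_\Lambda)=\alpha(\zeta)+\gamma(\zeta)\sigma_v,\qquad\mu_J(\sigma_v\mid\zeta)=\tanh\theta(\zeta).$$
Since $v\in\Omega^\circ$, we have $|\theta|\le2d\max_eb_e$. Put
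$$h_J=\mu_J(\phi\mid\zeta)=\alpha+\gamma\tanh\theta.$$
Then $\omega(\Lambda,J)\le\omega(\Lambda',J)+4\max|\gamma|$, so it suffices to bound $\gamma$.

(a) By the Markov property, $\alpha$ and $\gamma$ do not depend on $\zeta_u$, while flipping $\zeta_u$ changes $\theta$ by $\pm2b_{uv}$. This flip therefore changes $h_J$ by at least $c|\gamma(\zeta)|$.

(b) Let $\omega^*$ be the largest of the three values $\omega(\Lambda',J')$. Reversing $J_{vu_i}$ leaves $\alpha,\gamma$ unchanged and subtracts $2b_{vu_i}J_{vu_i}\zeta_{u_i}$ from $\theta$. Hence
$$h_J-h_{J^{vu_i}}=J_{vu_i}\,\zeta_{u_i}\,\gamma(\zeta)\,c_i(\zeta),\qquad c_i(\zeta)\ge c.$$
Both differences have oscillation at most $2\omega^*$. If $c\max|\gamma|>2\omega^*$, each of them has a constant strict sign. But their product has the sign of $J_{vu_1}J_{vu_2}\zeta_{u_1}\zeta_{u_2}$, which is not constant. So $\max|\gamma|\le2\omega^*/c$. ∎

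**Lemma 7.** Let $x\in\{\pm1\}^k$ be random, with each possible value having probability at least $c_0$. Obtain $y$ by flipping its coordinates independently, with probabilities in a fixed compact subset of $(0,1/2)$. For every function $h$ and real $a$,
$$\max_x|h(x)-a|\le C(k,c_0)\max_y\big|\mathbb E[h(x)\mid y]-a\big|,$$
where $x$ ranges over its possible values.

*Proof.* The channel matrix sends the vector $\mathbb P(x)(h(x)-a)$ to the vector $\mathbb P(y)(\mathbb E[h\mid y]-a)$. It is a tensor product of $k$ two-by-two matrices with bounded inverses. ∎

Apply Lemma 7 to $x=(\sigma_e)_{e\in E(Q)}$, distributed according to (3) with the edges of $E(Q)$ deleted. Each possible value has probability at least $c$, because $Q\subset\Omega^\circ$. The function $h=\mu_{J'}(\phi\mid\sigma_Q)$ is flip-invariant and $Q$ is connected, so $h$ is a function of $x$. With flip probabilities $1/(1+e^{2b_e})$, conditioning on $y$ restores the core edges with couplings $y$. Thus
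$$\omega(Q,J')\le C\max\{|F(J'')-F(J')|:J''=J'\text{ off }E(Q)\}.$$
Proposition 5 therefore reduces to the following statement:
$$\text{for every }J\text{ there is a sealed }J'\text{ with }\ \omega(B_{n+2},J)\le C\,\omega(Q,J').\tag{4}$$

## 4. Proof of (4)

### 4.1 The cage

Put $\|y\|=\max_{i<j}(|y_i|+|y_j|)$. Let $r$ be large, $P=\{y:\|y\|\le r\}$ and $n=r+1$. Then $P\subset B_n^\circ$, and every outside neighbour $v$ of $P$ has $\|v\|=r+1$. In this section, $O(\cdot)$ is uniform in $r$.

For $\|v\|=r+1$, order the absolute coordinates of $v$ as $a_1\ge a_2\ge\cdots$, with $a_3=0$ if $d=2$. Call $v$ *generic* if $a_2\ge a_3+2$. A nongeneric $v$ is determined up to $O(1)$ choices by $a_3,\dots,a_d$, so there are $O(r^{d-2})$ of them.

A generic $v$ has exactly two neighbours in $P$. They are obtained by moving one of its two largest coordinates one step towards zero. Moving both gives a vertex $v^-\in P$, and these four vertices form a plaquette $\square_v$.

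These plaquettes are edge-disjoint. Indeed, an edge of $\square_v$ either has $v$ as its only end outside $P$, or lies in $P$ and has $v^-$ as its end of smaller $\ell^1$ norm. Moreover $v^-$ determines $v$.

Let $J^*$ equal $-1$ on one of the two edges of $\square_v$ at $v$, for each generic $v$, and $+1$ elsewhere. Let $E_0$ be the set of edges of $E(P)$ that lie in no $\square_v$. It contains every edge whose ends both have norm less than $r$.

**Lemma 8.** Suppose $J$ differs from $J^*$ on at most $k$ of the edges that touch $P$ and are not in $E_0$. Then every minimal $\sigma$ satisfies
$$\sum_{e\in E_0}J_e\mathbf 1[\sigma_e=-1]\le2k+O(r^{d-2}).$$

*Proof.* Let $\sigma'$ equal $+1$ on $P$ and $\sigma$ elsewhere, so that $H_J(\sigma)-H_J(\sigma')\le0$. The edges of $E_0$ contribute the left side to this difference.

Under $J^*$, each $\square_v$ is frustrated. It has at least one unsatisfied edge in $\sigma$ and exactly one in $\sigma'$, so its contribution is nonnegative. Only $O(r^{d-2})$ other edges leave $P$. Replacing $J^*$ by $J$ changes these contributions by at most $2k$. ∎

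### 4.2 Dimension two

**Moving to the core.** Let $\Diamond_k=\{y:|y_1|+|y_2|\le k\}$ and $Q=B_{200}$. Enlarge $B_{n+2}$ to $\Diamond_{2n+4}$, and set all couplings inside it to $J^*$. This does not decrease $\omega$.

For $k=2n+4,\dots,201$, pass from $\Diamond_k$ to $\Diamond_{k-1}$ as follows. Put $j=10+10(k\bmod10)$.

1. Remove the four axis vertices by Lemma 6(a), using their inner neighbours.
2. In the first quadrant write $v_i=(i,k-i)$. The vertex $u_i=(i,k-1-i)$, for $1\le i\le k-2$, has outer neighbours $v_i$ and $v_{i+1}$. By Lemma 6(a), remove $v_1,\dots,v_{j-1}$ using $u_1,\dots,u_{j-1}$. Then remove $v_{k-1},\dots,v_{j+1}$ using $u_{k-2},\dots,u_j$.
3. Remove $v_j$ by Lemma 6(b), using its two inner neighbours.
4. Treat the other quadrants symmetrically.

Finally enlarge $\Diamond_{200}$ to $Q$. We obtain $J'$ satisfying the inequality in (4).

In the cell, $J'$ differs from $J^*$ by at most one *flipped edge* at each site $(\pm j,\pm(k-j))$. These sites are at mutual $\ell^1$ distance at least $10$, and there are four for each $k$.

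**Sealing.** Change $J'$ arbitrarily on $E(Q)$, and let $\sigma$ be minimal. The *domino* of a flipped edge is the set of seven edges in its two adjacent plaquettes. Dominoes are pairwise disjoint.

Call a flipped edge *good* if its domino lies in $E_0\setminus E(Q)$. All but $O(1)$ of the negative edges of $E_0$ are good flipped edges.

A plaquette contains an even number of disagreeing edges, meaning edges with $\tau_e=-1$. So if the middle edge of a domino disagrees, at least two of its other edges do. On the domino of a good edge, every configuration $\tau$ therefore satisfies
$$\sum_eJ'_e\mathbf 1[\tau_e=-1]\ge\tfrac13\sum_e\mathbf 1[\tau_e=-1].\tag{5}$$

Lemma 8 applies with $k=O(1)$. Together with (5), it shows that $\sigma$ has at most $A$ disagreeing edges in $E_0$, for an integer $A\ge210$ independent of $r$. Fix $r=20A$ and $D=B_{3A}$.

By pigeonhole, $\sigma$ is constant on $\partial B_{k_1}$ for some $k_1\in[A,2A]$, and on $\partial B_{k_2}$ for some $k_2\in[4A,5A]$. More than $A$ disjoint horizontal paths join these cycles, so the two constants agree.

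Let $S$ be the set of spins of the opposite sign between the cycles. Flipping $S$ lowers the energy by the sum of $J'_e$ over the edges leaving $S$. All negative edges in this sum are good. By (5), applied to the configuration that is $-1$ exactly on $S$, the sum is positive unless $S=\varnothing$. Hence $\sigma$ is constant on $\partial D$, and $J'$ is sealed.

### 4.3 Dimension at least three

Write $\Pi(a,b;w)=\{a,\dots,b\}\times\{-w,\dots,w\}^{d-1}$. Lemma 6 gives two operations, each of which loses only a bounded factor in $\omega$.

*Sweeping.* If $b\ge a+2$, we can pass from $\Pi(a,b;w)$ to $\Pi(a+1,b;w+1)$ without changing couplings. Enlarge to the union of the two boxes. Then remove each vertex of layer $y_1=a$ by Lemma 6(a), using its neighbour in the next layer. The mirror operation is also allowed.

*Shrinking.* We can pass from a box to any sub-box with at least three vertices per side, changing couplings only inside the original box. To remove one face, choose $v_0$ in its relative interior. Remove the other vertices of the face by Lemma 6(b), in decreasing order of $\ell^1$ distance from $v_0$. Each has an inward neighbour and a neighbour in the face closer to $v_0$. Then remove $v_0$ by Lemma 6(a), using its inward neighbour.

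**Moving to the core.** Put $A=3^{d-1}$, $\ell=2A+2$, and
$$T=\Pi(-n-3,-\ell;1),\qquad Q=\Pi(0,1;\ell+3),\qquad D=\Pi(-1,2;\ell+4).$$

1. Set the couplings in $B_{n+2}$ to $J^*$, and enlarge to $\Pi(-n-3,n+2;n+2)$.
2. Sweep left to $\Pi(-n-3,-n-1;3n+5)$, which is disjoint from the cell. Shrink to $\Pi(-n-3,-n-1;1)$.
3. Enlarge to the tube $T$, and shrink to $\Pi(-\ell-2,-\ell;1)$.
4. Enlarge to $\Pi(-\ell-2,1;1)$, and sweep right to $Q$.

All these sets lie in $\Omega^\circ$. We obtain $J'$ satisfying the inequality in (4). In the cell, $J'=J^*$ except on $E(T)$.

**Sealing.** Change $J'$ arbitrarily on $E(Q)$, and let $\sigma$ be minimal. We use a discrete form of the density estimate for minimal surfaces. The constants in this argument are independent of $r$.

Put $X=T\cup Q$ and $\rho=\lfloor r/3\rfloor$. The set $X$ contains $O(r)$ edges and $d\ge3$. So Lemma 8 shows that $B_{\rho+1}$ contains $O(r^{d-2})$ disagreeing edges.

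A set occupying at most half of a cube of side $k$ has edge boundary in the cube at least $c/k$ times its size [3]. After a global flip, we may therefore assume that
$$B_{\rho+1}\text{ contains }O(r^{d-1})\text{ minus spins.}\tag{6}$$

For a set $U\subset B_\rho\setminus X$ of minus spins, define:

- $\lambda(U)$, the number of axis-parallel lattice lines that meet $U$ and miss $X$;
- $z(U)$, the number of edges from $U$ to minus spins outside $U\cup X$.

*Claim 1. We have $\lambda(U)\le z(U)+A$. If $U$ misses a layer $\{y_1=t\}$ with $-\ell<t<0$, then $\lambda(U)\le z(U)$.*

Let $e_X$ count the edges from $U$ to $X$, and $e_+$ those from $U$ to plus spins outside $X$. All edges touching $U$ have coupling $+1$. Flipping $U$ cannot lower the energy, so $e_+\le e_X+z(U)$. Equivalently,
$$e_++z(U)-e_X\le2z(U).$$
Split $U$ into maximal runs along lattice lines, in all $d$ directions. A run contributes $2$, $0$ or $-2$ to the left side, according as $0$, $1$ or $2$ of its two end edges lead to $X$. At least $\lambda(U)$ runs contribute $2$.

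Since $T$ and $Q$ are boxes, a run contributing $-2$ must join $T$ to $Q$. It then crosses every layer $-\ell<t<0$, and there are at most $A$ such runs. This proves the claim.

*Claim 2. The set $U$ meets at most $\lambda(U)$ layers $\{y_1=t\}$, and $\lambda(U)\ge c|U|^{(d-1)/d}$.*

Each layer meets $X$ in a box or not at all. Layers have dimension at least two, so every point of a layer outside $X$ lies on a line in that layer that misses $X$. This gives the first assertion.

The set $X$ meets $O(1)$ lines in the first coordinate direction, and $O(1)$ lines within each layer. So the total number of lines meeting $U$ is $O(\lambda(U))$. The Loomis–Whitney inequality says that the product of the sizes of the $d$ coordinate projections of $U$ is at least $|U|^{d-1}$. Thus at least $|U|^{(d-1)/d}$ lines meet $U$, which proves the claim.

Let $U_k$ be the set of all minus spins in $B_k\setminus X$, and $V_k=|U_k|$. Then $z(U_k)\le V_{k+1}-V_k$. Put $k_1=\lfloor\rho/2\rfloor$.

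Suppose $\lambda(U_{k_1})\ge2A$. For $k_1\le k\le\rho$ the claims give
$$V_{k+1}-V_k\ge\tfrac12\lambda(U_k)\ge cV_k^{(d-1)/d}.$$
As $V_k\ge1$, this implies $V_{k+1}^{1/d}\ge V_k^{1/d}+c$. Hence $V_\rho\ge cr^d$, contradicting (6) for large $r$.

So $\lambda(U_{k_1})<2A$. By Claim 2, $U_{k_1}$ misses one of the $2A$ layers $-\ell<t\le-2$, and $V_{k_1}=O(1)$. For large $r$ there is therefore $k\in[\ell+4,k_1-1]$ with $U_{k+1}=U_k$.

The set $U=U_k\cap\{y_1>t\}$ has $z(U)=0$ and misses layer $t$. By the two claims it is empty. Thus $\sigma=+1$ on $\partial D=D\setminus Q$, and $J'$ is sealed.

Fixing a sufficiently large $r$ completes the proof of (4), and of Proposition 5. ∎

## 5. The adversary costs as much as extra noise

We treat two inference problems together. In each, $x$ is uniform on a group $\Gamma$ of edge signs. We observe $J_e=x_e\eta_e$, with independent noise signs $\eta_e$, and estimate $f(x)$.

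The lattice is cut into boxes called *tiles*, each containing one cell. The *block* of a tile is the union of the $5^d$ tiles around and including it.

**Box.** Here $\Gamma$ consists of the gradients of configurations $\xi$ on $B_K$ with $\xi=+1$ on $\partial B_K$, and $f=\xi_0$. The tiles are the translates of $B_n$ by $(2n+1)\mathbb Z^d$. A tile is *active* if its block lies in $B_{K-1}\setminus\{0\}$.

**Torus.** Here $\Gamma$ consists of the signs on the edges of $(\mathbb Z/L)^2$ whose product around every plaquette is $+1$. Let $\kappa(x)\in\{\pm1\}^2$ be the products along a horizontal and a vertical loop, and let $f$ be a function of $\kappa(x)$. For $L\ge(2n+1)^2$, cut each coordinate circle into intervals of length $2n+1$ or $2n+2$. The products of these intervals are the tiles, and all are active.

A cell is active if its tile is. An edge is active if it has an end in an active tile. Let $\bar J$ be the result of the adversary acting on all active cells. Write
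$$\operatorname{mmse}(f\mid Y)=\mathbb E\big(f-\mathbb E[f\mid Y]\big)^2.$$

**Proposition 9.** For compact $I\subset(0,1/2)$ there is $\delta>0$, independent of $K$, $L$ and $f$, with the following property. Let $J$ have noise $p\in I$. Let $\tilde J$ have noise $p+\delta$ on active edges and $p$ elsewhere. Then
$$\operatorname{mmse}(f\mid\tilde J)\le\operatorname{mmse}(f\mid\bar J).$$

*Proof.* Fix a compact interval $I'\subset(0,1/2)$ with $I$ in its interior. Give active edges noise $t\in I'$ and the other edges noise $p$. Let the adversary attack each active cell independently with probability $s\le1/2$.

Let $Y$ consist of the resulting couplings and the set of attacked cells, and put $M(t,s)=\operatorname{mmse}(f\mid Y)$. This is a smooth function, also of the individual edge and cell parameters $t_e$ and $s_B$. We show that
$$\partial_tM\le C_*\,\partial_sM.\tag{7}$$

*The local model.* Fix an active edge $e$ and an active tile that it touches. Let $\Omega$ be the block of this tile. In coordinates centred at the tile's cell, $e\in E(B_{n+2})$ and $\Omega\supset B_{5n+2}$.

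Every cell is contained in $\Omega$ or disjoint from it. Let $O$ be the part of $Y$ concerning edges outside $E(\Omega)$ and cells outside $\Omega$. For the rest of the local argument, $J$ denotes the couplings on $E(\Omega)$ before the attack. Put $F_O(J)=\mathbb E[f\mid O,J]$.

This function has the form (3). Indeed, on $E(\Omega)$, $x$ is the gradient of a configuration $\sigma$, whose global sign we choose uniformly. Given $O$, every $\sigma$ has positive probability. Flipping a spin in $\Omega^\circ$ preserves the prior, $f$ and the likelihood of $O$. Hence $W=\mathbb P(\sigma\mid O)$ and $\phi=\mathbb E[f\mid\sigma,O]$ are flip-invariant functions of $\sigma_{\partial\Omega}$. Bayes' rule gives (3), with each coefficient equal to $\beta_p$ or $\beta_t$.

For an active cell $B\subset\Omega$, put
$$G_B=\max|F_O(J')-F_O(J'')|,$$
over pairs that are sealed in $B$ and differ only on its core.

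*The cost of an attack.* The function $M$ is affine in $s_B$. By orthogonality of conditional expectations, $\partial_{s_B}M$ is the mean squared difference between the Bayes estimates with $B$ unattacked and with $B$ attacked.

With probability at least $2^{-5^d}$, no other cell of $\Omega$ is attacked. Given this event and $O$, every value of $J$ has probability at least $c$. A pair $J',J''$ attaining $G_B$ produces a single observation when $B$ is attacked. The estimate from that observation is at distance at least $G_B/2$ from one of $F_O(J')$ and $F_O(J'')$. Hence
$$\partial_{s_B}M\ge c\,\mathbb EG_B^2.\tag{8}$$

*The cost of noise.* Let $\hat f(Y)=\mathbb E[f\mid Y]$. Let $Y^e$ be the observation obtained if $J_e$ is reversed before the attack. An extra reversal with probability $\varepsilon$ raises $t_e$ by $\varepsilon(1-2t)$. We may keep using $\hat f$ at the higher noise level, so
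$$(1-2t)\,\partial_{t_e}M\le\mathbb E(f-\hat f(Y^e))^2-\mathbb E(f-\hat f(Y))^2\le\mathbb E\big(F_O(J)-\hat f(Y^e)\big)^2.$$
For the second inequality, condition on $O$, $J$ and the attacked set. The conditional variance of $f$ cancels between the two terms.

The number $\hat f(Y^e)$ is an average of values $F_O(J')$, where $J'$ differs from $J^e$ only in cores of sealed active cells. Changing these cores one at a time, and then applying Proposition 5, gives
$$|F_O(J)-\hat f(Y^e)|\le|F_O(J)-F_O(J^e)|+\sum_{B\subset\Omega}G_B\le C\sum_{B\subset\Omega}G_B.$$
By (8), it follows that $\partial_{t_e}M\le C\sum_{B\subset\Omega}\partial_{s_B}M$. Each cell occurs for boundedly many $e$, so summing over active edges proves (7).

*Integration.* Increase $C_*$ so that $\delta=1/(2C_*)$ satisfies $I+\delta\subset I'$. By (7), $M(p+u,\frac12-C_*u)$ is nonincreasing for $0\le u\le\delta$. Therefore
$$\operatorname{mmse}(f\mid\tilde J)=M(p+\delta,0)\le M(p,\tfrac12)\le\operatorname{mmse}(f\mid\bar J).$$
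The last step holds because $\bar J$ can be computed from $Y$ by attacking the remaining cells. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Use the box problem. Neither $\sigma_0$ nor $g$ involves a spin in an active cell. The couplings outside $E(B_K)$ are independent of $\xi$ and of the couplings inside. So (1), Lemma 4 and Proposition 9 give
$$\begin{aligned}|\mathbb E_p\langle\sigma_0g\rangle_\beta|&\le\big|\mathbb E[\xi_0\langle\sigma_0g\rangle_{\beta,\bar J}]\big|+CK^de^{-2\beta}\\&\le\big\|\mathbb E[\xi_0\mid\bar J]\big\|_2+CK^de^{-2\beta}\\&\le\big\|\mathbb E[\xi_0\mid\tilde J]\big\|_2+CK^de^{-2\beta}.\end{aligned}$$

It remains to deal with the inactive edges, whose noise is still $p$. Put $R=6n+3$. Every inactive edge lies in $E(B_R)$ or has no end in $B_{K-R}$.

Reveal $\xi$ outside $B_{K-R-1}$, and reveal $x_R=(x_e)_{e\in E(B_R)}$. This can only increase the last norm, and it makes the observations on inactive edges redundant. Absorbing the revealed boundary spins into the couplings, we get
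$$\big\|\mathbb E[\xi_0\mid\tilde J]\big\|_2\le\big\|\mathbb E[\xi_0\mid J^\#,x_R]\big\|_2,$$
where $J^\#$ is the observation in the box problem on $B_{K-R}$ with noise $p+\delta$ everywhere.

Condition on $J^\#$ off $E(B_R)$. The posterior is a Gibbs measure with bounded couplings, so every possible value of $x_R$ has probability at least $c$. Lemma 7 with $a=0$ gives
$$\big|\mathbb E[\xi_0\mid J^\#,x_R]\big|\le C\max_{J'}\big|\mathbb E[\xi_0\mid J^\#=J']\big|,$$
where $J'$ agrees with $J^\#$ off $E(B_R)$. Each such $J'$ has conditional probability at least $c$. Squaring and averaging, we conclude from (1) that
$$\big\|\mathbb E[\xi_0\mid J^\#,x_R]\big\|_2^2\le C\big\|\mathbb E[\xi_0\mid J^\#]\big\|_2^2=Cq_{K-R}(p+\delta).\qquad∎$$

### Proof of Theorem 3

Write the error as a sign vector $\eta$. Its syndrome is the list of its plaquette products. A correction $\hat\eta$ has the same syndrome, and it succeeds exactly when $\kappa(\eta\hat\eta)=(1,1)$.

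Take $x$ uniform on $\Gamma$ and put $J=x\eta$. Then $J$ has the same syndrome as $\eta$, and is independent of $\eta$ given that syndrome. Corrections correspond to elements $\hat x=J\hat\eta$ of $\Gamma$. The weight of a correction is $\#\{e:J_e\hat x_e=-1\}$, and success means $\kappa(\hat x)=\kappa(x)$. So $P_L^{\rm ML}$ is the Bayes error for estimating $\kappa(x)$ from $J$.

On each cell, a minimum-weight $\hat x$ is the gradient of a minimal configuration. In each sealed cell it therefore equals $+1$ on $E(\partial D)$. Its restriction to $E(D)$ can then be replaced by the gradient of any configuration that is constant on $\partial D$, without leaving $\Gamma$ or changing $\kappa$.

Hence the set of minimizers is a Cartesian product. It has one factor for each sealed $E(D)$, and an outer factor for the remaining edges. The outer factor is the same for $J$ and $\bar J$, and the outer part of $\hat x$ determines $\kappa(\hat x)$.

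Under each of the three tie-breaking rules, the decoder's estimate $\hat\kappa$ can therefore be generated from $\bar J$ and independent randomness.

For $a\in\{\pm1\}^2$ let $f_a=\mathbf 1[\kappa(x)=a]$. Every probability vector $\pi$ satisfies $1-\max_a\pi_a\le\sum_a\pi_a(1-\pi_a)$. All edges of the torus are active, so Proposition 9 gives
$$\begin{aligned}P_L^{\rm ML}(p+\delta)&\le\sum_a\operatorname{mmse}(f_a\mid\tilde J)\le\sum_a\operatorname{mmse}(f_a\mid\bar J)\\&\le\sum_a\mathbb E\big(f_a-\mathbf 1[\hat\kappa=a]\big)^2=2P_L^{\rm MW}(p).\end{aligned}$$

Finally, $p_{\rm MW}>0$ by [6]. Also $p_{\rm MW}\le p_{\rm ML}<1/2$. To see this, simulate noise $p$ by erasing each edge with probability $2p$. For $p$ near $1/2$ the remaining edges form a subcritical percolation [7]. With high probability they contain no noncontractible cycle, and so reveal nothing about $\kappa(x)$.

Taking $I=[p_{\rm MW}/2,p_{\rm MW}]$ now gives $p_{\rm ML}\ge p_{\rm MW}+\delta$. ∎
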